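\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate,mathtools}
\usepackage[T1]{fontenc}
\usepackage[margin=24truemm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainA}{Main Theorem A}
\newtheorem*{mainB}{Main Theorem B}

\newcommand{\GD}{\operatorname{D}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\HM}{\mathcal{H}}
\newcommand{\QM}{\widetilde{\mathcal{M}}}
\newcommand{\zm}{\zeta^{\mathfrak m}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\bh}{\boldsymbol{h}}
\newcommand{\bk}{\boldsymbol{k}}
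\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\wt}{wt}

\title[The lifting problem for multiple Eisenstein series]{Hoffman generators and the lifting problem\\ for multiple Eisenstein series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which correction terms are needed to lift an arbitrary motivic relation among multiple zeta values to multiple Eisenstein series. We show that the multiple Eisenstein series form a free differential algebra over the quasimodular forms. As generators one can take series with entries two and three, together with series whose normalized Fourier coefficients are rational and whose constant term is zero. A Lie algebra of Rankin--Cohen brackets decides whether a given relation can be corrected by derivatives alone. This is possible for all relations of weight $k$ exactly when $k\leq7$ or $k=9$. The remaining obstruction has a larger exponential growth rate than the space of multiple zeta values itself.
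\end{abstract}

\maketitle

\section{Introduction}

In this paper we describe, for every motivic relation among multiple zeta values, what has to be added to turn it into an identity among multiple Eisenstein series. These series go back to Gangl, Kaneko and Zagier \cite{GKZ}. For $k_1,\ldots,k_r\geq2$ and $\tau$ in the upper half-plane, they are
\[
 G(k_1,\ldots,k_r)=\sum_{\substack{\lambda_1\succ\cdots\succ\lambda_r\succ0\\ \lambda_i\in\ZZ\tau+\ZZ}}\frac{1}{\lambda_1^{k_1}\cdots\lambda_r^{k_r}}
 =\zeta(k_1,\ldots,k_r)+\sum_{n\geq1}a_nq^n\qquad(q=e^{2\pi i\tau}).
\]
The points $m\tau+n$ are ordered lexicographically by $(m,n)$, and Eisenstein summation is used if $k_1=2$. The constant term is the multiple zeta value $\sum_{n_1>\cdots>n_r>0}n_1^{-k_1}\cdots n_r^{-k_r}$. We call $k_1+\cdots+k_r$ the weight and $r$ the depth.

Together with $1$, these series span a $\QQ$-algebra $\EE$, which contains the quasimodular forms $\QM=\QQ[G(2),G(4),G(6)]$. Bachmann, Kanno and Maesaka \cite{BKM} proved that $\EE$ is stable under
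\[
 \GD=(2\pi i)^2q\frac{d}{dq}\,.
\]
Bachmann and Kanno \cite{BK} proved that $\EE=\bigoplus_k\EE_k$ is graded by weight, and that it carries a derivation $\delta$ with
\[
 \delta G(2,k_2,\ldots,k_r)=-\tfrac12G(k_2,\ldots,k_r),\qquad \delta G(k_1,\ldots,k_r)=0\quad(k_1\geq3).
\]

In \cite{Ba1}, Bachmann asks which relations among multiple zeta values lift to $\EE$. He points to two kinds of series which the constant term cannot see, namely derivatives and cusp forms (see also \cite{BKu}). He then shows that Zagier's formula \cite{Z} for $\zeta(2,\ldots,2,3,2,\ldots,2)$ lifts once multiples of derivatives are added. One instance is
\begin{equation}\label{eq:five}
 \tfrac{11}{2}G(5)=3G(2)G(3)-G(3,2)+\tfrac12\GD G(3).
\end{equation}
We treat all motivic relations at once, and we find that a third kind of correction term is needed.

Let $\HM$ be the algebra of motivic multiple zeta values $\zm(\bk)$. By Brown's theorem \cite[Theorems 1.1 and 8.1]{Br1}, there is a set $\mathcal L$ of indices with entries in $\{2,3\}$ such that $\HM$ is the polynomial ring in $\zm(2)$ and the $\zm(\bh)$ with $\bh\in\mathcal L$. We fix any such set and write $\mathcal L_k$ for its part of weight $k$.

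\begin{mainA}
There are finite sets $\mathcal C_k\subset\EE_k\cap(2\pi i)^kq\QQ[[q]]$ whose union $\mathcal C$ has the following properties.
\begin{enumerate}[(i)]
\item The algebra $\EE$ is the polynomial ring over $\QQ$ in the algebraically independent elements
\begin{equation}\label{eq:variables}
 G(2),\ \GD G(2),\ \GD^2G(2),\qquad \GD^mG(\bh),\ \GD^m\kappa\qquad(m\geq0,\ \bh\in\mathcal L,\ \kappa\in\mathcal C).
\end{equation}
\item The rule $G(\bk)\mapsto\zm(\bk)$ defines an algebra homomorphism $\zm\colon\EE\to\HM$. Its kernel $\mathcal K$ is generated by the elements \eqref{eq:variables} other than $G(2)$ and the $G(\bh)$.
\end{enumerate}
\end{mainA}

Thus every index $\bk$ has exactly one formula of the shape \eqref{eq:five}. It consists of the polynomial which expresses $\zm(\bk)$ in the Hoffman generators, terms containing a derivative, and terms containing an element of $\mathcal C$. Our second result says when the last terms can be avoided.

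Let $\mathcal I\subset\mathcal K$ be the ideal generated by $\GD\EE$. It contains the cusp forms in $\QM$, so it covers both kinds of series mentioned in \cite{Ba1}. We say that a relation $\sum c_{\bk}\zm(\bk)=0$ \emph{lifts up to derivatives} if $\sum c_{\bk}G(\bk)\in\mathcal I$. By the harmonic product, this notion also applies to polynomial relations.

In Section~\ref{sec:motivic} we show that the generators of the motivic Lie algebra act on $\EE$ by derivations $\partial_3,\partial_5,\ldots$, which are given on indices by Goncharov's formula. Put
\[
 \fb=\text{the Lie algebra generated by all }(\ad\delta)^m\partial_k,\qquad
 \fr=\{\xi\in\fb\mid[\GD,\xi]=0\}.
\]
The Lie algebra $\fr$ contains the $\partial_k$ and their Rankin--Cohen brackets in the sense of \cite{Ba2}. The first of these which involves $\delta$ is
\[
 \xi_8=[\partial_3,[\partial_3,\delta]].
\]

\begin{mainB}
\begin{enumerate}[(i)]
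\item An element $F\in\EE_k$ lies in $\mathcal I$ if and only if $\xi_1\cdots\xi_sF$ has constant term zero for all $s\geq0$ and all $\xi_1,\ldots,\xi_s\in\fr$.
\item All motivic relations of weight $k$ lift up to derivatives if and only if $k\leq7$ or $k=9$. A linear motivic relation also lifts up to derivatives if its terms have depth at most two, or depth at most three and odd weight.
\item The Hilbert series $E(X)$ of $\EE$ and $Q(X)$ of $\EE/\mathcal I$ have the same radius of convergence $\rho$, and $\rho^{-1}>1.36$. As $X\to\rho$ from below, we have
\[
 E(X)\to\infty,\qquad \frac{\log Q(X)}{\log E(X)}\to1-\rho^2 .
\]
\end{enumerate}
\end{mainB}

The test in (i) involves only multiple zeta values, since $\delta$ and the $\partial_k$ act on indices. In (iii) we get $Q(X)/E(X)\to0$, and in this sense derivatives account for almost all of $\mathcal K$. On the other hand, the dimensions of $\HM$ have growth rate $1.3247\ldots$, so $\mathcal K/\mathcal I$ has a strictly larger growth rate than $\HM$.

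We illustrate the results in weight eight. Put
\begin{equation}\label{eq:kappa}
 \kappa_8=3G(4,2,2)-2G(2,4,2)-6G(3,3,2)-4G(3,2,3)-8G(2,3,3)+\tfrac79G(8).
\end{equation}
The part of depth three was found by Yu \cite[Remark 1.2]{Y}, as a series which has rational normalized Fourier coefficients without being quasimodular. The expansion given there yields
\[
 (2\pi i)^{-8}\kappa_8=-\tfrac1{432}\bigl(q-6q^2-276q^3-1820q^4+\cdots\bigr),
\]
so the constant term of \eqref{eq:kappa} is a relation among multiple zeta values. We will compute $\xi_8\kappa_8=6$. Hence no multiples of derivatives or cusp forms can correct this relation, and one may take $\mathcal C_8=\{\kappa_8\}$.

The closest earlier results concern \emph{formal} multiple Eisenstein series. Bachmann \cite{Ba2} constructed an $\mathfrak{sl}_2$-action on their Lie algebra and introduced the Rankin--Cohen brackets, and our Lemma~\ref{lem:sl2} is the analogue of his Theorem~B. Bachmann and Burmester \cite{BB} showed that the formal algebra is the tensor product of $\QM$ with a Hopf algebra, and they expect the same for $\EE$. We do not assume any comparison between the formal algebra and $\EE$. Instead we let complex conjugation act on Fourier coefficients, as in \cite{Y,Ba1}, and recognize this action as the single-valued element of the motivic Galois group \cite{Br2}. We then realize $\delta$ as the Ihara action of $xy+yx$ modulo $y^2$, and use this to show that $\fb$ acts freely.

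We do not determine the numbers $\dim\EE_k$, for which a formula is conjectured in \cite{O,BKM}. They determine the numbers $|\mathcal C_k|$ by \eqref{eq:hilbert} below. The conjectured dimensions would give $|\mathcal C_k|=1,0,1,1,2$ for $k=8,\ldots,12$.

\section{The motivic derivations}\label{sec:motivic}

In this section we construct the derivations $\partial_k$. We use three known facts about $\EE$.
\begin{enumerate}
\item[(E1)] The algebra $\EE$ is graded by weight, and the Fourier expansion $\EE\otimes\CC\to\CC[[q]]$ is injective \cite[Main Theorem B]{BK}.
\item[(E2)] The maps $\GD$ and $\delta$ are derivations of $\EE$, and $[\delta,\GD]$ is multiplication by $k$ on $\EE_k$. The kernel of $\delta$ is spanned by $1$ and the series with $k_1\geq3$ \cite[Main Theorem A]{BK}.
\item[(E3)] If $F=\sum a_nq^n\in\EE_k$ is a combination of series with $k_1\geq3$, and $\overline{a_n}=(-1)^ka_n$ for all $n\geq0$, then $F$ is a modular form of weight $k$ for $\mathrm{SL}_2(\ZZ)$ \cite[Theorem 1.3]{Y}.
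\end{enumerate}
By (E1), the modular form in (E3) lies in $\QQ[G(4),G(6)]$.

Let $A=\QQ\langle x,y\rangle$, with the pairing $\langle\ ,\ \rangle$ for which the words are orthonormal. Put $z_k=x^{k-1}y$, and let $\fH\subset A$ be spanned by the words in $z_2,z_3,\ldots$, including $1$. We call them \emph{$z$-words} and regard $G$ as a linear map $\fH\to\EE$. All other words span
\[
 J=yA+Ax+Ay^2A.
\]
Hence $N=A/J$ is the graded dual of $\fH$. We give $N$ the concatenation product of $z$-words.

For $\psi\in A$, let $d_\psi$ be the derivation of $A$ with $d_\psi(x)=0$ and $d_\psi(y)=[y,\psi]$. The Ihara action and the Ihara bracket are
\[
 s_\psi(a)=\psi a+d_\psi(a),\qquad \{\psi,\phi\}=s_\psi(\phi)-s_\phi(\psi).
\]
They satisfy $[d_\psi,d_\phi]=d_{\{\psi,\phi\}}$ and $[s_\psi,s_\phi]=s_{\{\psi,\phi\}}$. For a power series $\Psi$ with constant term $1$, put
\[
 S_\Psi(a)=\Psi\cdot a(x,\Psi^{-1}y\Psi).
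\]
If $\mu$ has no constant term, then $\exp(s_\mu)S_\Psi=S_{\exp(s_\mu)\Psi}$. The operators $s_\psi$ and $S_\Psi$ preserve each of the three summands of $J$, so they act on $N$ or on its completion. In particular the transpose $\partial_\psi$ of $s_\psi$ preserves $\fH$.

Let $\Phi=\sum_w\zeta(w)w$ be the generating series of the shuffle regularized multiple zeta values. Let $\mathbf g=\sum_v\tilde g(v)v$, where $v$ runs over the $z$-words, $\tilde g(1)=1$, and
\[
 \tilde g(z_{k_1}\cdots z_{k_r})=\prod_{j=1}^r\frac{(-2\pi i)^{k_j}}{(k_j-1)!}\sum_{\substack{m_1>\cdots>m_r>0\\ n_1,\ldots,n_r>0}}n_1^{k_1-1}\cdots n_r^{k_r-1}q^{m_1n_1+\cdots+m_rn_r}.
\]
The Goncharov coproduct is dual to $(\Psi,a)\mapsto S_\Psi(a)$. The theorem of Bachmann and Tasaka \cite[Theorem 1.1]{BT} on the Fourier expansion therefore reads
\begin{equation}\label{eq:BT}
 G(w)=\langle S_\Phi\,\mathbf g,w\rangle\qquad(w\in\fH).
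\end{equation}

Let $\fg\subset A$ be the motivic Lie algebra. It is a graded space of Lie polynomials which is closed under the Ihara bracket. We need the following properties, see \cite[Section 5]{DG} and \cite[Section 2]{Br1}.
\begin{enumerate}
\item[(M1)] The Lie algebra $\fg$ is generated by elements $\psi_k$ of odd weight $k\geq3$, where $\psi_k$ equals $(\ad x)^{k-1}y$ up to terms of higher degree in $y$.
\item[(M2)] For $\psi\in\fg$ we have $[y,\psi]\in[x-y,A]$. This expresses that the conjugacy class of the residue at infinity is preserved, see also \cite[Proposition 5.7]{Dr}.
\item[(M3)] For $\psi\in\fg$, the map $\partial_\psi$ induces a derivation of $\HM$ through $\zm\colon A\to\HM$. There is a $\fg$-equivariant isomorphism of graded algebras $\HM\cong\mathcal O(\exp\fg)\otimes\QQ[\zm(2)]$, where $\fg$ acts by translation on the first factor.
\end{enumerate}
We note three consequences of (M3). First, $\HM^{\fg}=\QQ[\zm(2)]$. Second, a nonzero homogeneous element of $\HM$ can be moved by repeated application of $\fg$ to a nonzero multiple of a power of $\zm(2)$, whose period is not zero. So for homogeneous $w$ we have
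\begin{equation}\label{eq:test}
 \zm(w)=0\iff\zeta(\partial_{\phi_1}\cdots\partial_{\phi_s}w)=0\ \text{ for all }s\geq0\text{ and }\phi_1,\ldots,\phi_s\in\fg.
\end{equation}
Third, if two homomorphisms $\HM\to\RR$ agree on $\zm(2)$, then their generating series differ by an operator $\exp(s_\mu)$ with $\mu\in\prod_k\fg_k\otimes\RR$.

\begin{prop}\label{prop:descent}
For $\psi\in\fg$, the map $\partial_\psi$ preserves $\ker G$. It induces a derivation of $\EE$ which commutes with $\GD$ and kills $\QM$.
\end{prop}

\begin{proof}
Define an $\RR$-linear map $\flat\colon\EE\otimes\RR\to\CC[[q]]$ by
\[
 F^\flat=(-1)^k\sum_n\overline{a_n}q^n\qquad\text{for }F=\sum_na_nq^n\in\EE_k.
\]
By (E1), it is a well-defined injective algebra homomorphism. It commutes with $\GD$, because $\GD$ has even weight and $(2\pi i)^2$ is real. Conjugating the coefficients of $\tilde g(v)$ multiplies it by $(-1)^{\wt v}$, and $\Phi$ is real. With $\Phi^-=\Phi(-x,-y)$, equation \eqref{eq:BT} thus gives
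\[
 G(w)^\flat=\langle S_{\Phi^-}\mathbf g,w\rangle .
\]
The series $\Phi$ and $\Phi^-$ come from two homomorphisms $\HM\to\RR$ which agree on $\zm(2)$. Hence $\Phi=\exp(s_\mu)\Phi^-$ for some $\mu=\sum_k\mu_k$ with $\mu_k\in\fg_k\otimes\RR$. This is the single-valued element of \cite{Br2}. For $T=\exp(\sum_k\partial_{\mu_k})$ we obtain
\begin{equation}\label{eq:T}
 G(Tw)^\flat=\langle\exp(s_\mu)S_{\Phi^-}\mathbf g,w\rangle=G(w)\qquad(w\in\fH\otimes\RR).
\end{equation}
Since $\flat$ is injective, $T$ preserves $\ker G\otimes\RR$. For the same reason, the induced map on $\EE\otimes\RR$ is multiplicative, commutes with $\GD$, and fixes $G(2)$, $G(4)$ and $G(6)$.

The operator $T-1$ lowers the weight. Therefore $\log T=\sum_k\partial_{\mu_k}$ preserves $\ker G\otimes\RR$ and induces a derivation which commutes with $\GD$ and kills $\QM$. The space $\ker G$, the product and $\GD$ are homogeneous, so each $\partial_{\mu_k}$ has these properties, and they pass to commutators.

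It remains to show that the $\mu_k$ generate $\fg\otimes\RR$. The coefficient of $z_k$ in $\Phi=\exp(s_\mu)\Phi^-$ gives $\langle\mu_k,z_k\rangle=2\zeta(k)$ for odd $k\geq3$. Brackets in $\fg$ have degree at least two in $y$. So $\mu_k\equiv2\zeta(k)\psi_k$ modulo brackets, and we conclude by (M1) and $\zeta(k)\neq0$.
\end{proof}

We write $\partial_k$ for the derivation of $\EE$ induced by $\psi_k$.

\begin{prop}\label{prop:constant}
\begin{enumerate}[(i)]
\item The rule $G(w)\mapsto\zm(w)$ defines a $\fg$-equivariant algebra homomorphism $\zm\colon\EE\to\HM$, which vanishes on $\GD\EE$.
\item If $F\in\EE_k$ is killed by $\fg$, then $(2\pi i)^{-k}F\in\QQ[[q]]$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Let $w$ be homogeneous with $G(w)\in\GD\EE$, which includes the case $G(w)=0$. By Proposition~\ref{prop:descent}, each $G(\partial_{\phi_1}\cdots\partial_{\phi_s}w)$ lies in $\GD\EE$ and so has constant term zero. Now \eqref{eq:test} gives $\zm(w)=0$. Thus the map is well defined and kills $\GD\EE$, and it is equivariant by construction. For homogeneous $F$ and $F'$, induction on the weight shows that $\zm(FF')-\zm(F)\zm(F')$ is killed by $\fg$. Its period is zero, so it vanishes.

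(ii) By (M3), there is a homomorphism $\HM\to\RR$ which sends $\zm(2)$ to $\zeta(2)$ and each $\HM_j$ into $(2\pi i)^j\QQ$. Its generating series has the form $\Psi=\exp(s_\nu)\Phi$ with $\nu\in\prod_j\fg_j\otimes\RR$. If $F=G(w)$ with $w$ of weight $k$, then
\[
 F=G(\exp(\partial_\nu)w)=\langle S_\Psi\,\mathbf g,w\rangle\in(2\pi i)^k\QQ[[q]].\qedhere
\]
\end{proof}

\section{The action of $\fb$}\label{sec:free}

In this section we compute the invariants of $\fb$ and show that its action is free. We write $\fb_k$ and $\fr_k$ for the parts of $\fb$ and $\fr$ which lower the weight by $k$. They have finite dimension and vanish for $k<3$. An element of $\fb_k$ maps $\EE_k$ to $\EE_0=\QQ$, and in this way it defines a linear form on $\EE_k$.

\begin{prop}\label{prop:invariants}
We have $\EE^{\fb}=\QM$.
\end{prop}

\begin{proof}
The algebra $\QM$ is stable under $\delta$ and killed by $\fg$, so it is killed by $\fb$. Conversely, let $F\in\EE^\fb$ be homogeneous and nonzero, and let $d$ be maximal with $\delta^dF\neq0$. Since $[\delta,\fb]\subset\fb$, the element $F'=\delta^dF$ is killed by $\fg$. It satisfies $F'^\flat=F'$ by \eqref{eq:T}, so (E2) and (E3) give $F'\in\QQ[G(4),G(6)]$. The element $F-\frac{(-2)^d}{d!}G(2)^dF'$ lies in $\EE^\fb$ and is killed by $\delta^d$. The claim follows by induction on $d$.
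\end{proof}

\begin{thm}\label{thm:free}
If $\xi\in\fb_k$ vanishes on $\EE_k$, then $\xi=0$.
\end{thm}

\begin{proof}
We work in $B=A/Ay^2A$, which has the words without a factor $yy$ as a basis. The maps $d_\psi$ and $s_\psi$ and the Ihara bracket descend to $B$, and $N=B/(yB+Bx)$. Put
\[
 c=xy+yx .
\]
In $B$ we have $[y,c]=0$. So $d_c=0$, and $s_c$ acts on $N$ as left multiplication by $z_2$. Its transpose removes an initial $z_2$, which means that $\delta$ is induced by $-\frac12\partial_c$. Consequently $\xi$ is induced by $\partial_\psi$ for some $\psi$ of weight $k\geq3$ in the Lie algebra generated by $\fg$ and $c$ under the Ihara bracket.

Let $a\mapsto a'$ be the derivation of $B$ with $x'=1$ and $y'=0$, and put $u=x-y$. We claim that
\begin{equation}\label{eq:two}
 \psi'=0,\qquad [y,\psi]\in[u,B].
\end{equation}
A direct calculation gives $\{\phi_1,\phi_2\}'=\{\phi_1',\phi_2\}+\{\phi_1,\phi_2'\}$ and $\{y,\phi\}=0$. We have $c'=2y$, and $\phi'=0$ for every Lie polynomial $\phi$ of degree at least two. This proves the first claim. The second claim says that $d_\psi(u)\in[u,B]$. It holds for $\fg$ by (M2), and for $c$ because $d_c=0$. It passes to brackets, since $d_1u=[u,b_1]$ and $d_2u=[u,b_2]$ imply
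\[
 [d_1,d_2]u=\bigl[u,\,[b_1,b_2]+d_1b_2-d_2b_1\bigr].
\]

Next we show that $\psi\in yB$. The words $vx^m$, with $v$ a $z$-word and $m\geq0$, form a basis of $B/yB$. Write $\psi\equiv\sum_mv_mx^m$ with $v_m\in\fH$. For a $z$-word $w$ of weight $k$ we have $\xi G(w)=\langle\psi,w\rangle$, so the hypothesis says that $v_0=0$. The derivation $a\mapsto a'$ preserves $yB$, and modulo $yB$ it preserves $\fH$. Thus $\psi'=0$ gives $(m+1)v_{m+1}\equiv-v_m'$ for all $m$, and all $v_m$ vanish.

It follows that $[y,\psi]=-\psi y\in By$. By \eqref{eq:two} we can write $[y,\psi]=[u,b]$ with $b$ homogeneous, and then
\begin{equation}\label{eq:b}
 ub\equiv bx\pmod{By}.
\end{equation}
Every homogeneous solution $b$ of \eqref{eq:b} is a multiple of a power of $u$. Indeed, in positive degree write $b=b_0x+b_1y$. Since $Bx\cap By=0$, we get $ub_0x=bx$, and hence $b=ub_0$. Then $ub_0=b\equiv b_0x$ modulo $By$, so $b_0$ is a solution of smaller degree.

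We conclude that $[y,\psi]=[u,b]=0$. Therefore $d_\psi=0$ and $s_\psi(B)=\psi B\subset yB$. So $s_\psi$ is zero on $N$, and $\xi=0$.
\end{proof}

We now turn to the $\mathfrak{sl}_2$-structure. Put $e=\ad\GD$ and $f=\ad\delta$. Let $\fb^{l,m}$ be the span of the iterated brackets of $l$ generators $f^{m_i}\partial_{k_i}$ with $m_1+\cdots+m_l=m$. The sum of the $\fb^{l,0}$ is the image of $\fg$.

\begin{lem}\label{lem:sl2}
The map $e$ sends $\fb_k$ onto $\fb_{k-2}$, with kernel $\fr_k$. The space $\fr$ is spanned by the image of $\fg$ and the spaces $\fr\cap\fb^{l,m}$ with $l\geq2$ and $m\geq1$.
\end{lem}

\begin{proof}
Let $\xi$ be a derivation which lowers the weight by $j$. By (E2) we have $ef\xi-fe\xi=j\xi$. If $e\xi=0$, it follows that
\begin{equation}\label{eq:verma}
 ef^m\xi=m(j+m-1)f^{m-1}\xi\qquad(m\geq1).
\end{equation}
This applies to $\xi=\partial_j$ by Proposition~\ref{prop:descent}. Hence $e\fb^{l,m}\subset\fb^{l,m-1}$, where $\fb^{l,-1}=0$, and clearly $f\fb^{l,m}\subset\fb^{l,m+1}$.

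We show by induction that $\fb_k=\sum_mf^m\fr_{k-2m}$. If this holds for $k-2$, then $ef$ is invertible on $\fb_{k-2}$ by \eqref{eq:verma}. So $e$ is surjective and $\fb_k=\fr_k\oplus f\fb_{k-2}$, which completes the induction.

By \eqref{eq:verma} again, $fe$ is diagonalizable on $\fb_k$, with kernel $\fr_k$ and image $f\fb_{k-2}$. The projection onto $\fr_k$ is therefore a polynomial in $fe$, and it preserves each $\fb^{l,m}\cap\fb_k$. It kills $\fb^{1,m}$ for $m\geq1$, because this space lies in $f\fb$.
\end{proof}

The last ingredient is a standard slice argument. Let $R=\bigoplus_{k\geq0}R_k$ be a commutative graded algebra with $R_0=\QQ$. Let $\mathfrak a=\bigoplus_{k\geq1}\mathfrak a_k$ be a graded Lie algebra acting on $R$ by derivations, such that $\mathfrak a_k$ lowers the degree by $k$. We call a finite family $P_k$ in $R_k$ \emph{dual to $\mathfrak a_k$} if $\xi\mapsto(\xi p)_{p\in P_k}$ is an isomorphism $\mathfrak a_k\to\QQ^{P_k}$.

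\begin{lem}\label{lem:slice}
If $P_k$ is dual to $\mathfrak a_k$ for every $k$, then $R$ is the polynomial ring over $R^{\mathfrak a}$ in the members of the $P_k$.
\end{lem}

\begin{proof}
Let $R^{(k)}$ be the subalgebra killed by the ideal $\bigoplus_{j>k}\mathfrak a_j$. It is stable under $\mathfrak a$ and contains $R_0,\ldots,R_k$. On $R^{(k)}$, the elements of $\mathfrak a_k$ act as commuting locally nilpotent derivations with common kernel $R^{(k-1)}$. There is a basis $(\xi_p)$ of $\mathfrak a_k$ such that $\xi_pp'$ is $1$ for $p=p'$ and $0$ otherwise. By Taylor's formula, $R^{(k)}$ is the polynomial ring over $R^{(k-1)}$ in $P_k$. Finally, $R^{(0)}=R^{\mathfrak a}$ and $R=\bigcup_kR^{(k)}$.
\end{proof}

\section{Proof of the Main Theorems}\label{sec:proof}

\begin{proof}[Proof of Main Theorem A]
By (M3) and the choice of $\mathcal L$, the $\zm(\bh)$ with $\bh\in\mathcal L_k$ are dual to $\fg_k$. By Proposition~\ref{prop:constant}(i), so are the $G(\bh)$. In particular we may regard $\fg_k$ as a subspace of $\fr_k$. Lemma~\ref{lem:slice} shows that $\EE$ is the polynomial ring over $\EE^\fg$ in the $G(\bh)$.

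By Theorem~\ref{thm:free}, the map $\EE_k\to\fr_k^*$ is surjective. It kills every product of two elements of positive weight. So it is already surjective on the sum of $\EE_k^\fg$ and the span of the $G(\bh)$ with $\bh\in\mathcal L_k$. The second summand maps isomorphically to $\fg_k^*$, and the first one maps to zero there. Hence $\EE^\fg_k$ maps onto $(\fr_k/\fg_k)^*$.

Choose $\mathcal C_k\subset\EE_k^\fg$ mapping bijectively to a basis of $(\fr_k/\fg_k)^*$. For $\kappa\in\mathcal C_k$ we have $\zm(\kappa)\in\HM^\fg=\QQ[\zm(2)]$. This is zero for odd $k$. For even $k$ we subtract a multiple of $G(2)^{k/2}$, which is killed by $\fb$. So we may assume that $\zm(\kappa)=0$, and then $\kappa\in(2\pi i)^kq\QQ[[q]]$ by Proposition~\ref{prop:constant}(ii). By construction, the family
\[
 P_k=\{G(\bh)\mid\bh\in\mathcal L_k\}\cup\mathcal C_k
\]
is dual to $\fr_k$.

Let $\widetilde P_k$ be the family of all $\GD^mp$ with $m\geq0$ and $p\in P_{k-2m}$. It consists of $P_k$ and $\GD\widetilde P_{k-2}$. For $\xi\in\fb_k$ and $F\in\EE_{k-2}$ we have $\xi F=0$, and so
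\[
 \xi(\GD F)=-(e\xi)(F).
\]
By Lemma~\ref{lem:sl2}, the sequence $0\to\fr_k\to\fb_k\xrightarrow{e}\fb_{k-2}\to0$ is exact. It follows by induction on $k$ that $\widetilde P_k$ is dual to $\fb_k$. Lemma~\ref{lem:slice} and Proposition~\ref{prop:invariants} now show that $\EE$ is the polynomial ring over $\QM$ in the $\GD^mp$. By Ramanujan's differential equations, $\QM$ is the polynomial ring in $G(2)$, $\GD G(2)$ and $\GD^2G(2)$. This proves (i).

The homomorphism in (ii) is that of Proposition~\ref{prop:constant}(i). It sends $G(2)$ and the $G(\bh)$ to algebraically independent elements, and all other variables \eqref{eq:variables} to zero. This proves (ii).
\end{proof}

\begin{cor}
If $F\in\EE\otimes\CC$ does not lie in $\QM\otimes\CC$, then $F,\GD F,\GD^2F,\ldots$ are algebraically independent over $\QM\otimes\CC$.
\end{cor}

\begin{proof}
Among the variables $\GD^mp$ with $p\in\bigcup_kP_k$ which occur in $F$, choose one with maximal $m$. Then $\GD^{m+j}p$ occurs in $\GD^jF$, but in none of $F,\ldots,\GD^{j-1}F$.
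\end{proof}

For Main Theorem B we need some explicit linear forms on $\EE$. Write $L_a$ for left multiplication by $a$ on $N$. From the definition of $s_\psi$ we get
\[
 s_\psi(z_ja)=[\psi,x^{j-1}]y\,a+z_js_\psi(a).
\]
Let $\sigma_k$ be the derivation of the concatenation algebra $N$ which sends $z_j$ to the class of $[\psi_k,x^{j-1}]y$. Then on $N$ we have
\begin{equation}\label{eq:left}
 s_c=L_{z_2},\qquad [s_{\psi_k},L_a]=L_{\sigma_k(a)}.
\end{equation}

\begin{lem}\label{lem:explicit}
\begin{enumerate}[(i)]
\item We have $\xi_8\in\fr$ and $\xi_8\kappa_8=6$. Moreover $\kappa_8\in\EE^\fg\cap\mathcal K$.
\item Coefficientwise, we have $E(X)\geq\bigl(1-X^2-\frac{X^5}{1-X^2}\bigr)^{-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) By \eqref{eq:verma}, $e\xi_8=-3[\partial_3,\partial_3]=0$. From $\psi_3=[x,[x,y]]+[[x,y],y]$ we find
\[
 \sigma_3(z_2)=3[z_3,z_2],\qquad\sigma_3(z_3)=2[z_4,z_2],
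\]
and therefore
\[
 \sigma_3^2(z_2)=6(z_4z_2z_2-2z_2z_4z_2+z_2z_2z_4)+9(z_3z_3z_2-2z_3z_2z_3+z_2z_3z_3).
\]
By \eqref{eq:left}, $\xi_8G(w)=-\frac12\langle\sigma_3^2(z_2),w\rangle$ for $w$ of weight eight. Thus
\[
 \xi_8\kappa_8=-\tfrac12\bigl(6(3+4)+9(-6+8-8)\bigr)=6 .
\]
By \cite[Remark 1.2]{Y}, where the indices are written in the opposite order, $\kappa_8$ has real Fourier coefficients and constant term zero. So \eqref{eq:T} gives $T\kappa_8=\kappa_8$. Hence $\kappa_8$ is killed by all $\partial_{\mu_k}$, and so by $\fg$. Now \eqref{eq:test} shows that $\kappa_8\in\mathcal K$.

(ii) Let $a\in N$ be a product of factors $z_2$ and $\sigma_k(z_2)$, with $k\geq3$ odd. By \eqref{eq:left}, the transpose of $L_a$ is a polynomial in $\partial_c$ and the $\partial_{\psi_k}$, so it preserves $\ker G$. Hence $w\mapsto\langle a,w\rangle$ is a linear form on $\EE$, and it suffices to show that these products are linearly independent.

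Define the leading word of a nonzero element of $N$ to be the lexicographically largest among its words of least depth, where $z_2<z_3<\cdots$. Leading words are multiplicative. By (M1),
\[
 \sigma_k(z_2)=\sum_{j=1}^{k-1}(-1)^{j-1}\binom kjz_{k-j+1}z_{j+1}+(\text{terms of depth at least three}),
\]
and this has leading word $z_kz_2$. A word has at most one factorization into the words $z_2,z_3z_2,z_5z_2,\ldots$, so different products have different leading words.
\end{proof}

\begin{proof}[Proof of Main Theorem B]
A homogeneous element of $\QM$ with constant term zero lies in the ideal generated by $\GD G(2)$ and $\GD^2G(2)$. This applies to $\GD^3G(2)$ and to all cusp forms. So $\mathcal I$ is generated by those variables \eqref{eq:variables} which are proper derivatives, and
\begin{equation}\label{eq:quotient}
 \EE/\mathcal I=\QQ[G(2)]\bigl[\,p\mid p\in\textstyle\bigcup_kP_k\bigr]
\end{equation}
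is a polynomial ring. In it, $\mathcal K/\mathcal I$ is the ideal generated by $\mathcal C$.

(i) The ideal $\mathcal I$ is stable under $\fr$, and its elements have constant term zero. This gives one implication. For the other, apply Lemma~\ref{lem:slice} to the action of $\fr$ on $\EE/\mathcal I$. Comparing Hilbert series with \eqref{eq:quotient}, we get $(\EE/\mathcal I)^\fr=\QQ[G(2)]$. Let $F\in\EE_k\setminus\mathcal I$, and choose homogeneous $\xi_1,\ldots,\xi_s\in\fr$ with $\xi_1\cdots\xi_sF\notin\mathcal I$ and $s$ maximal. The class of $\xi_1\cdots\xi_sF$ is then invariant, so it equals $tG(2)^j$ with $t\in\QQ^\times$. The constant term is $t\zeta(2)^j\neq0$.

(ii) A nonzero homogeneous element of $\fb^{l,m}$ lowers the weight by a number which is at least $3l+2m$ and has the parity of $l$. For $l\geq2$ and $m\geq1$, this number is $8$ or at least $10$. By Lemma~\ref{lem:sl2}, we get $\fr_k=\fg_k$ and $\mathcal C_k=\varnothing$ for $k\leq7$ and $k=9$. Since $\EE_1=0$, we have $\mathcal K_k=\mathcal I_k$ in these weights.

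In weight eight, $\fr_8$ is spanned by $\fg_8$ and $\xi_8$. Lemma~\ref{lem:explicit}(i) therefore shows that we may take $\mathcal C_8=\{\kappa_8\}$. Since \eqref{eq:quotient} is a domain, the products $\kappa_8G(2)^aG(3)^b$ lie in $\mathcal K\setminus\mathcal I$. Their weights cover $k=8$ and all $k\geq10$.

Now let $F\in\mathcal K_k$ have depth at most two, or depth at most three with $k$ odd. We apply (i). By Lemma~\ref{lem:sl2}, we may assume that each $\xi_i$ is homogeneous and lies in $\fg$ or in some $\fb^{l,m}$ with $l\geq2$ and $m\geq1$. If all $\xi_i$ lie in $\fg$, then $\xi_1\cdots\xi_sF\in\mathcal K$, and its constant term is zero. Suppose that this is not the case. The maps $\delta$ and $\partial_j$ lower the depth by at least one, so $\fb^{l,m}$ lowers it by at least $l+m$. Hence $\xi_1\cdots\xi_sF=0$, except possibly when $F$ has depth three, $s=1$ and $(l,m)=(2,1)$. In that case $\xi_1F$ has depth zero and odd weight, so it vanishes too.

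(iii) Put $b_k=\dim\fb_k$ and $b(X)=\sum_kb_kX^k$. Lemma~\ref{lem:sl2} gives $|\mathcal L_k|+|\mathcal C_k|=\dim\fr_k=b_k-b_{k-2}$. By Main Theorem A and \eqref{eq:quotient},
\begin{equation}\label{eq:hilbert}
 E(X)=\frac{\prod_{k\geq3}(1-X^k)^{-b_k}}{(1-X^2)(1-X^4)(1-X^6)},\qquad
 Q(X)=\frac{\prod_{k\geq3}(1-X^k)^{-(b_k-b_{k-2})}}{1-X^2}.
\end{equation}
Let $\rho$ be the radius of convergence of $E$. It is positive, since $\dim\EE_k\leq2^k$. At $X=0.735$ we have $X^2+X^5/(1-X^2)>1$. So Lemma~\ref{lem:explicit}(ii) gives $\rho<0.735$, and $\rho^{-1}>1.36$.

The logarithm of $\prod_k(1-X^k)^{-b_k}$ is $\sum_{j\geq1}b(X^j)/j$. For $0<X<1$ this converges if and only if $b(X)$ does, so $b$ has radius $\rho$. The same holds for $(1-X^2)b(X)$, which has nonnegative coefficients, and hence for $Q$. Since $\rho^2<\rho$, the terms with $j\geq2$ have a bounded sum on $[0,\rho]$. Thus
\[
 \log E(X)=b(X)+O(1),\qquad\log Q(X)=(1-X^2)b(X)+O(1)\qquad(0\leq X<\rho),
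\]
and it remains to prove that $E(X)\to\infty$ as $X\to\rho$.

By \eqref{eq:hilbert} and the Poincar\'e--Birkhoff--Witt theorem,
\[
 U(X)=\sum_ju_jX^j=(1-X^4)(1-X^6)E(X)
\]
is the Hilbert series of the enveloping algebra of $\QQ\delta\oplus\fb$. This algebra is generated by $\delta,\partial_3,\partial_5,\ldots$, which is at most one element in each degree. Fix $n\geq1$. From a monomial in these generators, we repeatedly cut off the shortest initial segment of degree at least $n$, until the rest has degree less than $n$. The segments span a space whose Hilbert series is coefficientwise at most
\[
 V_n(X)=(u_0+\cdots+u_{n-1})\frac{X^n}{1-X}\,.
\]
So $U(X)\leq(1-V_n(X))^{-1}\sum_{j<n}u_jX^j$ coefficientwise. If $U(\rho)$ were finite, dominated convergence would give
\[
 (1-\rho)V_n(\rho)=\sum_{j<n}u_j\rho^j\cdot\rho^{n-j}\longrightarrow0\qquad(n\to\infty).
\]
For some $n$ and some $\rho<X<1$ we would then have $V_n(X)<1$, and $U(X)$ would converge. This contradicts the definition of $\rho$.
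\end{proof}

\end{document}
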